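# A short proof that every hyperbolic group has globally stable cylinders

Claude

*Autonomous unpublished manuscript*

**Abstract.** Petyt, Spriano and Zalloum proved that residually finite hyperbolic groups admit globally stable cylinders. We give an elementary proof that takes place in the Cayley graph and does not use residual finiteness. It therefore answers the question of Rips and Sela for all hyperbolic groups. Two supplements treat curve graphs and hyperbolic spaces embedded in products of quasitrees.

## 1. Introduction

Let a group $G$ act by isometries on a hyperbolic space $X$, and write
$$(x|y)_o=\tfrac12\big(d(o,x)+d(o,y)-d(x,y)\big).$$
Fix $\kappa\ge0$ such that any two points are joined by a *rough geodesic*, meaning a $(1,\kappa)$-quasigeodesic. If $X$ is a connected metric graph, any $\kappa\geq 0$ is allowed.

Following [RS, PSZ], we say that $(G,X)$ **admits globally stable cylinders** if there are constants $\theta,k,R$ and sets $C(x,y)\subset X$ such that, for all $x,y,z\in X$ and $g\in G$:

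- every rough geodesic $\gamma$ from $x$ to $y$ satisfies $\gamma\subset C(x,y)\subset\mathcal N_\theta(\gamma)$;
- $C(y,x)=C(x,y)$ and $C(gx,gy)=gC(x,y)$;
- inside the ball $B(x,(y|z)_x)$, the sets $C(x,y)$ and $C(x,z)$ agree outside a union of $k$ balls of radius $R$.

**Theorem 1.** *Let $G$ be any hyperbolic group, and let $X$ be its Cayley graph for any finite generating set. Then $(G,X)$ admits globally stable cylinders.*

**Previous results.** Rips and Sela [RS] proved this for $C'(1/8)$ groups and asked whether it holds for all torsion-free hyperbolic groups. Lazarovich and Sageev [LS] proved it for cubulated hyperbolic groups. The best previous result that I know is the residually finite case, due to Petyt, Spriano and Zalloum [PSZ, Theorem 1.1], and I know of no other proof of that case.

Their proof starts from the Bestvina–Bromberg–Fujiwara embedding of $G$ in a product of quasitrees [BBF2], which is where residual finiteness enters. They show that the embedding is quasimedian, and apply a generalised Sageev construction first to the factors and then to the image. They build cylinders in the resulting dual space and transfer them back to $G$.

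**What is new.** Our proof of Theorem 1, in Sections 2–4, needs no quasitrees, dual spaces or finite-index subgroups. It uses only basic inequalities for Gromov products, the Morse lemma, and the finiteness of balls in $G$. It also removes residual finiteness from the statement. This matters because hyperbolic groups that are not residually finite have now been announced [O, LM].

Sections 5 and 6 are not needed for Theorem 1. They give short proofs of the cylinder theorems for curve graphs and for subspaces of products of quasitrees [PSZ, Theorems 1.2 and 5.8]. We neither use nor reprove the embedding theorems of [PSZ].

**The idea.** Take a long element $w\in G$ and the set of points lying behind $w$, as seen from $1$. Enlarge this set by repeatedly absorbing the shadows of distant translates of the segment $[1,w]$. A counting argument shows that the set stays small. These enlarged sets decide which segments belong to the cylinder from $x$ to $y$. When $y$ is replaced by $z$, a segment stays in the cylinder if a later translate of it occurs before the two geodesics separate. So only the last few translates of each segment can be lost.

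Absorbing smaller sets of the same colour is a device from dimension theory; see Buyalo [Bu] and Lang–Schlichenmaier [LSch]. Here the colour of a segment is simply its $G$-orbit. The final count, with one bad place per colour, is in the spirit of [LS] and [PSZ, Proposition 5.6].

**Conventions.** Fix an integer $\delta\ge1$ such that, for all points of $X$,
$$(x|z)_o\ge\min\{(x|y)_o,(y|z)_o\}-\delta. \tag{1}$$
Repeatedly halving a sequence gives
$$(y_0|y_n)_o\ge\min_i\,(y_{i-1}|y_i)_o-\delta\lceil\log_2n\rceil. \tag{2}$$
We often use the identity $(p|y)_x+(x|y)_p=d(x,p)$. If $(x|y)_p\le c$ and $(x|y)_q\le c$, this identity and (1) give $(p|q)_x\ge\min\{d(x,p),d(x,q)\}-c-\delta$. That is,
$$(x|y)_p,\ (x|y)_q\le c\quad\Longrightarrow\quad d(p,q)\le|d(x,p)-d(x,q)|+2c+2\delta. \tag{3}$$
Finally, every geodesic $[x,y]$ satisfies the standard estimate $(x|y)_p\le d(p,[x,y])\le(x|y)_p+2\delta$.

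## 2. Chains of shadows stay small

Let $G$ and $X$ be as in Theorem 1. Write $|x|=d(1,x)$ and $(x|y)=(x|y)_1$. Let $V$ be the number of elements of $G$ of length at most $18\delta$. Choose a positive integer $T$ with
$$\delta\lceil\log_2(2VT+1)\rceil\le T,$$
and put $L=2T+14\delta$.

Fix $w\in G$ with $|w|=L$. For $g\in G$, define the *shadow*
$$U_g=\{y\in X:\ |g|+L+d(gw,y)\le|y|+14\delta\}.$$
Thus $y\in U_g$ when the path $1\to g\to gw\to y$ is almost geodesic. For $y,y'\in U_g$, the triangle inequality through $gw$ gives
$$(g|y)\ge|g|-7\delta,\qquad (y|y')\ge|g|+2T. \tag{4}$$

**Lemma 2.** *Let $n\geq1$, and suppose that $y_{i-1},y_i\in U_{g_i}$ for $i=1,\dots,n$. Then $(y_0|y_n)\ge m+T$, where $m=\min_i|g_i|$.*

*Proof.* We induct on $n$. The case $n=1$ follows from (4). If $g_i=g_j$ with $i<j$, delete $y_i,\dots,y_{j-1}$ and apply induction. So assume that the $g_i$ are distinct. Call an index $i$ *low* if $|g_i|<m+T$.

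We first count the low indices. For every $i\ge1$ we have $(y_1|y_i)\ge m+T$, by (4) if $i=1$ and by induction otherwise. So for low $i$, (1) and (4) give
$$(g_i|y_1)\ge\min\{(g_i|y_i),(y_i|y_1)\}-\delta\ge|g_i|-8\delta.$$
Equivalently, $(1|y_1)_{g_i}\le8\delta$. By (3), two such elements $g_i$ of equal length are within $18\delta$ of each other. There are $T$ possible lengths, so there are at most $VT$ low indices.

The other indices form at most $VT+1$ maximal runs of consecutive indices. Each run $i,\dots,j$ has fewer than $n$ terms, since some index is low. By induction, $(y_{i-1}|y_j)\ge(m+T)+T$. Each low index $i$ also satisfies $(y_{i-1}|y_i)\ge m+2T$, by (4).

We can therefore pass from $y_0$ to $y_n$ in at most $2VT+1$ steps, each with Gromov product at least $m+2T$. By (2) and the choice of $T$, we get $(y_0|y_n)\ge m+T$. ∎

Let $H_w$ be the smallest subset of $X$ that

- contains every $y$ with $|y|=L+d(w,y)$, and
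- contains every shadow $U_g$ with $|g|\ge L$ that it meets.

Each $y\in H_w$ is joined to a point $y_0$ of the first kind by a finite, possibly empty, chain of such shadows. Then $(w|y_0)=L$, and $(y_0|y)\ge L$ by Lemma 2 (or trivially, if the chain is empty). So $(w|y)\ge L-\delta$ by (1). In other words,
$$(1|y)_w\le\delta\qquad\text{for all }y\in H_w. \tag{5}$$

## 3. Active arrows

An *arrow* is an ordered pair $(a,b)$ of vertices at distance $L$. Its *label* is $a^{-1}b$, so there are finitely many labels. Put $H(a,b)=aH_{a^{-1}b}$. We call $(a,b)$ **active for $(x,y)$** if
$$y\in H(a,b)\quad\text{and}\quad x\in H(b,a).$$
This relation is $G$-invariant, and it is preserved by reversing both pairs.

**Lemma 3.** *Let $x,y,z\in X$, and write $h(p)=d(x,p)$.*

*(i) If $x,a,b,y$ lie in this order on a geodesic, then the arrow $(a,b)$ is active for $(x,y)$.*

*(ii) If $(a,b)$ is active for $(x,y)$, then $(x|y)_a\le 2\delta$ and $(x|y)_b\le2\delta$.*

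*(iii) Suppose that $(a,b)$ and $(a',b')$ have the same label and are both active for $(x,y)$. If $h(a)+L\le h(a')$ and $h(b')\le(y|z)_x$, then $(a,b)$ is active for $(x,z)$.*

*Proof.* (i) This is immediate from the definition of $H_w$.

(ii) By (5), $(a|y)_b\le\delta$ and $(b|x)_a\le\delta$. The second inequality gives $(a|x)_b\ge L-\delta>2\delta$. By (1),
$$\min\{(a|x)_b,(x|y)_b\}\le(a|y)_b+\delta\le2\delta.$$
Hence $(x|y)_b\le2\delta$. The bound at $a$ is symmetric.

(iii) Translate so that $(a,b)=(1,w)$. Then $b'=a'w$. Let $t\in\{y,z\}$. By (ii), $(b'|y)_x\ge h(b')-2\delta$. Since $(y|z)_x\ge h(b')$, (1) gives $(b'|t)_x\ge h(b')-3\delta$ for both values of $t$. We now have
$$\begin{aligned}
d(a,a')&\le h(a')-h(a)+6\delta &&\text{by (ii) and (3)},\\
L&\le h(b')-h(a')+2\delta &&\text{since }(b'|x)_{a'}\le\delta\text{ by (5)},\\
d(b',t)&\le h(t)-h(b')+6\delta &&\text{since }(b'|t)_x\ge h(b')-3\delta.
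\end{aligned}$$
Adding these gives
$$|a'|+L+d(a'w,t)\le h(t)-h(a)+14\delta\le|t|+14\delta.$$
So both $y$ and $z$ lie in $U_{a'}$. Also $|a'|\ge h(a')-h(a)\ge L$. Since $y\in H_w$, the definition of $H_w$ gives $z\in H_w$. The other condition for being active, $x\in H(b,a)$, has not changed. ∎

## 4. The cylinders

It remains to thicken the active arrows. We state this step for any $(G,X)$ as in Section 1, so that it can be reused.

**Lemma 4.** *Suppose there are constants $N$ and $D>0$, and sets of "markers" $M(x,y)=M_1(x,y)\cup\dots\cup M_N(x,y)\subset X$, such that for all $x,y,z\in X$ and $g\in G$:*

*(a) $M(y,x)=M(x,y)$ and $M(gx,gy)=gM(x,y)$;*

*(b) $M^+(x,y):=M(x,y)\cup\{x,y\}$ is within Hausdorff distance $D$ of some rough geodesic from $x$ to $y$;*

*(c) if $p,q\in M_i(x,y)$ and $d(x,p)+D\le d(x,q)\le(y|z)_x-D$, then $p\in M(x,z)$.*

*Then $(G,X)$ admits globally stable cylinders, with $k=2N+1$.*

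*Proof.* Increasing $D$ preserves the hypotheses. By the Morse lemma, we may assume that $M^+(x,y)$ is at Hausdorff distance less than $D$ from every rough geodesic from $x$ to $y$, and that $(x|y)_p\le D$ for all $p\in M^+(x,y)$. Define
$$C(x,y)=\bigcup_{p\in M^+(x,y)}B(p,D).$$
The first two cylinder axioms hold with $\theta=2D$.

For the third, put $r=(y|z)_x$ and $h=d(x,\cdot)$. A point of $B(x,r)$ that lies in $C(x,y)\setminus C(x,z)$ is within $D$ of some $p\in M^+(x,y)\setminus M^+(x,z)$ with $h(p)\le r+D$.

If $h(p)\le r-D$, then $p\ne x,y$, so $p$ lies in some $M_i(x,y)$. By (c), the values of $h$ at two such points of the same $M_i(x,y)$ differ by less than $D$. By (3), these points form $N$ sets of diameter at most $3D+2\delta$. Exchanging $y$ and $z$ gives $N$ more such sets.

The remaining points $p$, from either side, satisfy $|h(p)-r|\le D$. They also satisfy $(x|y)_p\le D+\delta$. This is clear for $p\in M^+(x,y)$, and for $p\in M^+(x,z)$ it follows from
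$$(p|y)_x\ge\min\{h(p)-D,\ r\}-\delta=h(p)-D-\delta.$$
By (3), they form one set of diameter at most $4D+4\delta$. So $2N+1$ balls of radius $5D+4\delta$ suffice. ∎

**Proof of Theorem 1.** For each label $w$, let $M_w(x,y)$ be the set of endpoints of arrows with label $w$ that are active for $(x,y)$. We apply Lemma 4 with $D=3L$. Condition (a) is clear.

By Lemma 3(i), every point of a geodesic $[x,y]$ is within $L$ of $M^+(x,y)$. By Lemma 3(ii), every marker is within $4\delta$ of $[x,y]$. This gives (b).

For (c), let $p$ and $q$ be endpoints of active arrows $(a,b)$ and $(a',b')$ with the same label. The inequalities in (c) imply $d(x,a)+L\le d(x,a')$ and $d(x,b')\le(y|z)_x$. So Lemma 3(iii) gives $p\in M(x,z)$. ∎

This completes the proof of the main theorem.

## 5. Supplement: curve graphs

**Theorem 5** ([PSZ, Theorem 1.2]). *Let $X$ be the curve graph of a finite-type surface of positive complexity, and let $G$ be the mapping class group. Then $(G,X)$ admits globally stable cylinders.*

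We use two kinds of markers: arrows where subsurface projections are small, and boundaries of subsurfaces where they are large.

### Arrows

The graph $X$ is hyperbolic [MM1] and the action is acylindrical [Bo]. So there are positive integers $\ell,V$ such that, whenever $d(a,c)\ge\ell$, at most $V$ elements of $G$ move both $a$ and $c$ by at most $32\delta$. Choose $T$ as before, and put $L=2T+\ell+14\delta$. The label of an arrow is now its $G$-orbit.

Given an arrow $(a,b)$, use $a$ as basepoint. Each arrow $(a',b')$ with the same label has the shadow
$$\{y:\ |a'|+L+d(b',y)\le|y|+14\delta\}.$$
Lemma 2 holds for shadows of such arrows $(a_i,b_i)$, with $m=\min|a_i|$ and conclusion $(y_0|y_n)\ge m+T+\ell$. In its proof, every lower bound on a product $(y_i|y_j)$ gains $\ell$, and only the count of low indices changes.

For that count, write $(a_i,b_i)=g_i(a,b)$. Fix $c\in[a,b]$ with $d(a,c)=\ell$, and put $c_i=g_ic$. The triangle inequality gives
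$$|a_i|+\ell-14\delta\le|c_i|\le|a_i|+\ell,\qquad (c_i|y_i)\ge|c_i|-7\delta.$$
For low $i$ we have $|c_i|<m+T+\ell\le (y_1|y_i)$. As before, both $(a|y_1)_{a_i}$ and $(a|y_1)_{c_i}$ are then at most $8\delta$. If $i,j$ are low and $|a_i|=|a_j|$, then (3) gives $d(a_i,a_j)\le18\delta$ and $d(c_i,c_j)\le32\delta$. By acylindricity, there are again at most $VT$ low indices.

Define $H(a,b)$ as before, absorbing the shadows with $|a'|\ge L$. Lemma 3 holds with the same proof.

### Subsurfaces

Subsurfaces are proper, essential and connected, are not pairs of pants, and are taken up to isotopy. We view $\partial Y$ as a set of vertices of diameter at most $1$. For curves $u,v$ that cut $Y$, let $d_Y(u,v)$ be their subsurface projection distance. The following published facts hold for some constant $E>0$.

**(F1)** If $p\in\partial Y$ and $(u|v)_p\ge2$, then the curves $u,v$ cut $Y$ and $d_Y(u,v)\le E$. This follows from the bounded geodesic image theorem [MM2, Theorem 3.1].

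**(F2)** Any two curves $u,v$ are joined by a tight geodesic [MM2]. If $a$ is a vertex of it and $u,a,v$ cut $Y$, then $d_Y(u,a)\le E$ or $d_Y(a,v)\le E$ [W1, Lemma 4.1].

**(F3)** Call an arrow $(a,b)$ *thick* if $d_Y(a,b)\le10E$ for every $Y$ cut by both $a$ and $b$. There are finitely many orbits of thick arrows, because the Choi–Rafi formula bounds their intersection numbers ([CR]; see [W2] for curves).

**(F4)** Subsurfaces have a finite colouring, by the orbits of a finite-index normal subgroup of $G$, in which distinct subsurfaces of one colour have crossing boundaries [BBF1, Section 5.2]. For $W,Z\ne Y$ of the colour of $Y$, [BBFS, Theorem 4.1] gives $G$-invariant numbers $d'_Y(W,Z)$. They are symmetric and satisfy the triangle inequality. They differ by at most $E$ from $d_Y(u,v)$ whenever $u\in\partial W$ and $v\in\partial Z$ cut $Y$. Finally,
$$d'_Z(Y,W')>E\quad\Longrightarrow\quad d'_Y(W,W')=d'_Y(W,Z).$$

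The use of (F4) to obtain stability follows Durham–Minsky–Sisto [DMS].

*Proof of Theorem 5.* Finite-index subgroups of $G$ act coboundedly. So there is $s\ge1$ such that each $x\in X$ has a subsurface $W$ of each colour *near* it, meaning $\partial W\subset B(x,s)$. All subsurfaces in any one formula below have the same colour. If $W,W'$ are near points $u,v$ and $p\in\partial Y$, then (F1) and (F4) give
$$(u|v)_p\ge2s+2\quad\Longrightarrow\quad W,W'\ne Y\ \text{ and }\ d'_Y(W,W')\le2E. \tag{6}$$

Call $Y$ *active for $(x,y)$* if $d'_Y(W,W')>5E$ for some $W$ near $x$ and $W'$ near $y$. The markers are the endpoints of active thick arrows, sorted by label, and the boundary curves of active subsurfaces, sorted by colour. There are finitely many classes, and (a) is clear. We check (b) and (c) for large $D$.

(b) Markers are uniformly close to $[x,y]$, by Lemma 3(ii) and (6). Conversely, choose $[x,y]$ to be tight between its first and last vertices $x_0,y_0$. Let $(a,b)$ be an arrow along it, with $a$ at distance at least $L+s+5$ from both $x$ and $y$. It suffices to find a marker close to $a$. If the arrow is thick, then $a$ is itself a marker.

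Otherwise $d_Y(a,b)>10E$ for some $Y$. Let $p\in\partial Y$. By (F1), $(a|b)_p<2$, so $d(a,p)<L+2$. Hence $p$ is at distance at least $s+3$ from $x$ and $y$. Take $W,W'$ near $x,y$, and curves $u\in\partial W$, $u'\in\partial W'$. By (F1), $d_Y(u,x_0)\le E$ and $d_Y(u',y_0)\le E$.

By (F2), each of $a,b$ is $E$-close in $d_Y$ to one of $x_0,y_0$. They cannot be close to the same one, so $d_Y(x_0,y_0)>8E$. Therefore $d'_Y(W,W')>5E$, and $p$ is a marker.

(c) For arrows this follows from Lemma 3(iii), as before. Suppose that $Y$ and $Z$ are active for $(x,y)$, with witnesses $(W,W')$ and $(W_1,W_1')$. Let $p\in\partial Y$ and $q\in\partial Z$ satisfy the inequalities in (c). Take $W''$ near $z$. Then $W''\ne Y$, since $d(p,z)\ge2D$.

By the triangle inequality, $(x|p)_q$, $(y|y)_q$ and $(y|z)_q$ are all at least $D$. So (6) bounds each of $d'_Z(W_1,Y)$, $d'_Z(W_1',W')$ and $d'_Z(W_1',W'')$ by $2E$. Hence $d'_Z(Y,W')>E$ and $d'_Z(Y,W'')>E$. By (F4),
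$$d'_Y(W,W'')=d'_Y(W,Z)=d'_Y(W,W')>5E.$$
So $Y$ is active for $(x,z)$. Lemma 4 finishes the proof. ∎

## 6. Supplement: products of quasitrees

A *quasitree* is a geodesic space quasi-isometric to a tree. Let $\mu$ denote the coarse centre of a triple in a hyperbolic space. A map to a product of quasitrees is *quasimedian* if each coordinate commutes with $\mu$ up to bounded error.

**Theorem 6** ([PSZ, Theorem 5.8]). *Let $(G,X)$ be as in Section 1. Let $G$ act isometrically on a product of quasitrees $Q_1\times\dots\times Q_N$, preserving the product structure up to permuting the factors. If there is an equivariant quasimedian quasi-isometric embedding $f=(f_i)$ of $X$ in this product, then $(G,X)$ admits globally stable cylinders with $k=2N+1$.*

*Proof.* Below, $\approx$ and $O(1)$ denote errors depending only on the spaces and on $f$. Fix a rough geodesic $\gamma$ from $x$ to $y$. For $p\in X$, choose $\bar p\in\gamma$ with $\bar p\approx\mu(x,y,p)$, and put $h_i(p)=d(f_ix,f_ip)$.

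If $u$ precedes $v$ on $\gamma$, then $u\approx\mu(x,u,v)$, so $f_iu$ is within $O(1)$ of $[f_ix,f_iv]$. Hence $h_i(u)\le h_i(v)+O(1)$.

Say that $p$ *$i$-separates* $x$ from $y$ if every path from $f_ix$ to $f_iy$ meets $B(f_ip,K)$. In a quasitree, a geodesic lies in a uniform neighbourhood of every path with the same endpoints [Ma, Theorem 4.6]. So we can fix $K=O(1)$ such that every $p\in\gamma$ $i$-separates $x$ from $y$, for all $i$. Conversely, if $p$ $i$-separates $x$ from $y$, then $f_ip\approx\mu(f_ix,f_iy,f_ip)\approx f_i\bar p$.

Fix $\Delta$ much larger than these errors. Choose $L\ge4\kappa$ so that points at distance at least $L/2$ have images at least $\Delta$ apart in some factor. Let $M_i(x,y)$ be the union of all pairs $\{a,b\}$ such that $d(a,b)\le L$, $d(f_ia,f_ib)\ge\Delta$, and both points $i$-separate $x$ from $y$. Such a pair satisfies
$$|h_i(\bar a)-h_i(\bar b)|\ge\Delta-O(1). \tag{7}$$

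We apply Lemma 4 with $D$ much larger than $L$ and $\Delta$. Condition (a) is clear.

For (b), every point of $\gamma$ further than $L$ from $y$ is a marker. Conversely, $f_i$ is coarsely Lipschitz, so (7) shows that the projections $\bar a,\bar b$ are far apart. By hyperbolicity, a rough geodesic from $a$ to $b$ passes within $O(1)$ of $\gamma$. Thus $a$ and $b$ are within $L+O(1)$ of $\gamma$.

For (c), let $\{a,b\}$ and $\{a',b'\}$ be such pairs containing $p$ and $q$ respectively. On $\gamma$, the points $\bar a,\bar b$ precede $\bar a',\bar b'$, which precede $\bar z$. Applying (7) to $\{a',b'\}$ gives
$$h_i(a),\ h_i(b)\ \le\ h_i(\bar z)-\Delta+O(1)\ \le\ (f_iy|f_iz)_{f_ix}-\Delta+O(1).$$
So $[f_iy,f_iz]$ misses both $B(f_ia,K)$ and $B(f_ib,K)$. Therefore $a$ and $b$ also $i$-separate $x$ from $z$, and $p\in M(x,z)$. ∎
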